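\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\GW}{GW}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Lattices as Fundamental Groups]{Non-Archimedean Lattices as Fundamental Groups of Complex Surfaces}
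\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a lattice in a simple group of higher rank over a non-archimedean local field can be the fundamental group of a smooth complex quasi-projective surface. Known integrality theorems forbid this over $p$-adic fields. For each odd prime $p$ and each large odd $n$, we realize a lattice in $\SL_n(\F_p((t)))$. The main step presents this lattice as the quotient of an affine braid group by four relations, each of which is a small loop around a discriminant. The presentation is first proved for certain solvable subgroups and then globalized over the complex of hyperbolic planes. A computation in hermitian $K$-theory shows that no central extension remains.
\end{abstract}

\maketitle

\section{Introduction}

A problem going back to Serre asks which groups are fundamental groups of smooth complex varieties (see, e.g.,~\cite{ABCKT}). Lattices in simple groups are a basic test case. Over the real numbers, Hodge theory gives strong restrictions. The congruence subgroups of $\Sp_{2g}(\Z)$ occur, while $\SL_n(\Z)$ for $n\geq 3$ does not, by Simpson \cite{Simpson} for projective varieties and by Mochizuki \cite{Mochizuki} for quasi-projective ones. Over a non-archimedean local field, a torsion-free cocompact lattice of rank one is free, so it is the fundamental group of an affine curve. This leaves the question of whether a non-archimedean lattice of \emph{higher} rank can be the fundamental group of a smooth quasi-projective variety. Over $p$-adic fields the answer is no. Such a lattice has a rigid representation that is not integral, which the work of Esnault--Groechenig \cite{EG} and Esnault--Kerz \cite{EK} excludes (see Proposition~\ref{p:charzero}).

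That argument says nothing in positive characteristic, where every complex representation of a higher rank lattice has finite image \cite{Margulis}. Representations of fundamental groups in characteristic $p$ have been studied through harmonic maps to buildings \cite{GS}. Brunebarbe--Klingler--Totaro \cite{BKT} used them to produce symmetric differentials, and Deng--Yamanoi \cite{DY} constructed their Shafarevich morphisms and proved hyperbolicity theorems in the quasi-projective setting. These results constrain a variety that carries such a representation, but they do not decide whether the fundamental group can be a lattice. Nor do the recent surfaces of Hu--Wu \cite{HW}, whose infinite fundamental groups have no nontrivial linear representation over any field. To our knowledge, no higher rank lattice in a simple non-archimedean group has been realized before. The purpose of this paper is to realize an infinite family of them.

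Our lattices are unitary groups. Give $R=\F_p[t,t^{-1}]$ the involution $t\mapsto t^{-1}$, and let $M_k$ be the skew-hermitian form of rank $2k+1$ over $R$ with Gram matrix
\[(t-t^{-1})\oplus\begin{pmatrix}0&1\\-1&0\end{pmatrix}^{\oplus k}.\]
Write $\SU(M_k)$ for its group of isometries of determinant $1$.

\begin{theorem}\label{t:main}
Let $p$ be an odd prime, and let $n=2k+1$ be sufficiently large. Then $\SU(M_k)$ is a lattice in $\SL_n(\F_p((t)))$, and there is a smooth connected complex quasi-projective surface $X$ with
\[\pi_1(X)\cong \SU(M_k).\]
\end{theorem}

Thus $\pi_1(X)$ acts properly and with finite covolume on a thick Euclidean building of type $\tilde{A}_{n-1}$. The lattices are not cocompact. We do not treat cocompact lattices or the prime $2$.

The theorem reduces to a presentation of $\SU(M_k)$ (Proposition~\ref{p:presentation}). The affine braid group on $n$ strands is the fundamental group of a space of polynomials with distinct roots. It acts on the mod $p$ homology of a periodic hyperelliptic curve, and this homology is $M_k$. We prove that the image is $\SU(M_k)$ and that the kernel is generated by powers of the twists that arise when at most five roots collide. These relations are local, so they can be imposed by filling in the discriminant in a finite branched cover.

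We compare the two groups locally and then globalize. The local pieces are the groups obtained by pushing a pair of roots around the others. Modulo our relations, each is an extension of $\Z/2$ by a unipotent radical of $\SU(M_k)$. A covering space argument over the complex of hyperbolic planes, which is simply connected by a theorem of Friedrich \cite{Friedrich}, then shows that what is left of the kernel is central. To remove it, we prove that $H_2(\SU(M_k))=0$. Because $M_k$ is singular, this does not follow directly from hermitian $K$-theory, and we need a result on stabilizers of vectors.

The closest earlier work concerns ordinary braid groups. Assion \cite{Assion} (for $p=3$) and Wajnryb \cite{Wajnryb} presented the finite symplectic groups as their quotients. Brendle--Margalit--Putman \cite{BMP} showed that the kernel of the integral hyperelliptic representation is generated by squares of twists about three or five points. Their strategy of acting on a simply connected complex is one that we follow. Venkataramana \cite{Venkataramana} used unipotent radicals to prove that certain images of Burau representations are arithmetic. Our centrality argument is modeled on the classical one for Steinberg groups \cite[\S5]{Milnor}.

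The paper is arranged as follows. Section~\ref{s:unitary} collects what we need about unitary groups, and Section~\ref{s:braids} introduces the braid groups and their homological representation. The local comparison is carried out in Section~\ref{s:pushing}. In Section~\ref{s:realization}, we globalize it and construct the surface. Appendix~\ref{a:appendix} computes the low-degree stable homology of stabilizers.

\section{Unitary Groups}\label{s:unitary}

In this section, we describe the lattice, its low-degree homology, and a generating set.

\subsection{Definitions}

Fix an odd prime $p$. Write $\F=\F_p$ and $R=\F[t,t^{-1}]$, with $\bar t=t^{-1}$. The units $\alpha$ with $\alpha\bar\alpha=1$ form the group $A=\{\pm t^j\mid j\in\Z\}$. The subring $R^+=\{r\mid \bar r=r\}$ has the $\F$-basis consisting of $1$ and the $t^d+t^{-d}$ for $d\geq 1$. Group homology has integer coefficients, and $[x,y]=xyx^{-1}y^{-1}$.

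\begin{definition}
A \emph{form} is a free $R$-module $M$ of finite rank with an $R$-valued pairing that is linear in the first variable and satisfies $\ip{w,v}=-\overline{\ip{v,w}}$. It is \emph{nonsingular} if its Gram matrix is invertible over $R$. Its isometry group is $\U(M)$, and $\SU(M)$ is the subgroup of determinant $1$. A \emph{hyperbolic pair} is a pair $(e,f)$ with $\ip{e,e}=\ip{f,f}=0$ and $\ip{e,f}=1$. It spans a \emph{hyperbolic plane} $H$.
\end{definition}

If $\ip{v,v}=0$, then the transvection $\tau_v(x)=x+\ip{x,v}v$ lies in $\SU(M)$.

Let $(e,f)$ be a hyperbolic pair with orthogonal complement $M'\cong e^\perp/Re$. Let $\cU_e$ be the group of isometries that fix $e$ and act trivially on $e^\perp/Re$. Its elements are the maps
\[E(m,r)\colon\quad e\mapsto e,\qquad x\mapsto x-\ip{x,m}e\quad (x\in M'),\qquad f\mapsto f+m+re,\]
where $m\in M'$ and $\bar r-r=\ip{m,m}$. Setting $\theta(E(m,r))=m$ gives a central extension
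\[0\to R^+\to\cU_e\xrightarrow{\ \theta\ }M'\to 0,\]
in which $\tau_e=E(0,-1)$ and
\begin{equation}\label{e:commutator}
[E(m,r),E(m',r')]=E\bigl(0,\ip{m,m'}+\overline{\ip{m,m'}}\bigr).
\end{equation}
If an isometry multiplies $e$ by $\alpha\in A$ and is trivial on $e^\perp/Re$, then conjugation by it multiplies $\theta$ by $\alpha^{-1}$. Let $\cP_e\subset\SU(M)$ be the group of such isometries with $\alpha=\pm1$. It contains $\cU_e$ with index $2$. We define $\cU_f$ and $\cP_f$ using the pair $(f,-e)$.

\subsection{The lattice}

We have $M_k=Rm_0\perp H^k$ with $\ip{m_0,m_0}=t-t^{-1}$.

\begin{lemma}\label{l:lattice}
For $k\geq 1$, the inclusion $R\subset \F((t))$ makes $\SU(M_k)$ a lattice in $\SL_{2k+1}(\F((t)))$.
\end{lemma}

\begin{proof}
Let $s=t+t^{-1}$. Then $\SU(M_k)$ is the group of $\F[s]$-points of a special unitary group attached to the quadratic extension $\F(t)/\F(s)$. By reduction theory \cite{Harder}, it is a lattice in the group of points over the completion at $s=\infty$. This place splits into $t=0$ and $t=\infty$, so that group is $\SL_{2k+1}(\F((t)))$.
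\end{proof}

It will be useful to embed $M_k$ in a nonsingular form. Put $\delta=t^{-1}-t$, and let $V_k=(R\omega\oplus R\eta)\perp H^k$, where
\[\ip{\omega,\omega}=\delta,\qquad \ip{\omega,\eta}=1,\qquad\ip{\eta,\eta}=0.\]
Since $(\omega+\frac{\delta}{2}\eta,\eta)$ is a hyperbolic pair, $V_k\cong H^{k+1}$. We identify $M_k$ with $\omega^\perp$ by setting $m_0=\omega+\delta\eta$.

\begin{lemma}\label{l:stabilizer}
Restriction identifies the stabilizer of $\omega$ in $\SU(V_k)$ with $\SU(M_k)$.
\end{lemma}

\begin{proof}
Over $\F(t)$, an element $g\in\SU(M_k)$ has a unique extension fixing $\omega$. It sends $\eta$ to $\eta+(gm_0-m_0)/\delta$. Since $V_k=M_k\oplus R\eta$, it suffices to show that $gm_0\equiv m_0$ modulo each of $t-1$ and $t+1$. Modulo either one, $M_k$ is an alternating form whose radical is spanned by $m_0$. The action of $g$ on the symplectic quotient has determinant $1$, so $g$ is trivial on the radical.
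\end{proof}

\subsection{Stability and generation}

Let $\cX(M)$ be the simplicial complex whose simplices are the finite sets of mutually orthogonal hyperbolic pairs in $M$. We will use the following result, which allows singular forms.

\begin{theorem}[{\cite[Theorem~B and Section~3.1]{Friedrich}}]\label{t:friedrich}
There is an integer $k_0\geq 1$ such that, for every form $M$ having $H^{k_0}$ as an orthogonal summand,
\begin{enumerate}
\item $\cX(M)$ is connected and simply connected, and
\item the inclusion $\U(M)\to\U(M\perp H)$ and the inclusion of their commutator subgroups induce isomorphisms on $H_1$ and $H_2$.
\end{enumerate}
\end{theorem}

The theorem is stated in \cite{Friedrich} for quadratic modules over a ring of finite unitary stable rank. The principal ideal domain $R$ is such a ring, and because $2$ is invertible, our forms have unique quadratic refinements. Connectivity is proved there for the ordered version of $\cX(M)$, of which $\cX(M)$ is a retract.

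\begin{prop}\label{p:homology}
If $k\geq k_0$, then $H_1(\SU(M_k))=H_2(\SU(M_k))=0$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:stabilizer} and Theorem~\ref{t:stable} of the appendix, $\bigcup_j\SU(M_j)$ has trivial $H_1$ and $H_2$. The determinant maps $\U(M_j)$ onto $A$, so it identifies $H_1(\bigcup_j\U(M_j))$ with $A$. By Theorem~\ref{t:friedrich}, the same is true of $H_1(\U(M_j))$ for $j\geq k_0$. Hence $\SU(M_j)$ is the commutator subgroup of $\U(M_j)$ for such $j$, and stability for commutator subgroups gives the result.
\end{proof}

Two orthogonal hyperbolic pairs are exchanged by a \emph{swap}, which is the identity on their common complement and has determinant $1$. Suppose that $M$ is $M_j$ or $H^j$. If $j\geq k_0$, then connectedness shows that $\SU(M)$ is transitive on the vertices of $\cX(M)$. The complement of any hyperbolic pair is therefore isometric to $M_{j-1}$ or $H^{j-1}$, respectively. If $j>k_0$, it follows that $\SU(M)$ is also transitive on ordered edges.

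\begin{prop}\label{p:generation}
If $k\geq 2k_0$, then $\SU(M_k)$ is generated by $\cP_e$ and $\cP_f$ for any hyperbolic pair $(e,f)$.
\end{prop}

\begin{proof}
For $M=M_j$ or $H^j$ with $j>k_0$, let $E(M)$ be the group generated by $\cP_e$ and $\cP_f$. Take a hyperbolic pair $(e',f')$ orthogonal to $(e,f)$. The group $\Sp_4(\F)$ of the $\F$-span of these four vectors is generated by two opposite unipotent radicals, so it lies in $E(M)$. In particular, $E(M)$ contains the swap of the two pairs. Since $\cX(M)$ is connected and the action is transitive on ordered edges, $\U(M)$ is generated by this swap and the vertex stabilizer $\U(M')$. The latter normalizes $\cP_e$ and $\cP_f$. Thus $E(M)$ is normal, it does not depend on $(e,f)$, and
\begin{equation}\label{e:reduction}
\U(M)=E(M)\cdot\U(M').
\end{equation}
By iterating, $\U(H^k)=E(H^k)\cdot\U(H^{k_0})$. A product of swaps conjugates $\U(H^{k_0})$ to a subgroup that commutes with it, so $\U(H^k)/E(H^k)$ is abelian. Because $\SU(M_k)$ is perfect, it now suffices to show that $\SU(M_k)\subseteq E(M_k)\cdot\U(H^k)$.

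Choose $(e,f)$ in $H^k$, and let $g\in\SU(M_k)$. By \eqref{e:reduction}, we may suppose that $g$ fixes $e$ and $f$. Let $\SU(M_k)$ act on $V_k$ as in Lemma~\ref{l:stabilizer}, and put $\eta'=g\eta$. Since $\ip{\eta,m_0}=-1$, an element of $\cU_e$ with $\theta=m_0$ takes $\eta$ to $\eta+e$. Likewise, one with $\theta=gm_0$ takes $\eta'$ to $\eta'+e$. The difference $\eta'-\eta$ is orthogonal to $\omega$, $e$, and $f$. Hence some element of $\cU_f$ takes $\eta+e$ to a vector $\eta'+e+cf$. This vector is isotropic, so $c\in R^+$, and a central element of $\cU_f$ takes it to $\eta'+e$. After multiplying $g$ by an element of $E(M_k)$, we may therefore assume that it fixes both $\omega$ and $\eta$. It then lies in $\U(H^k)$.
\end{proof}

From now on, $n=2k+1$ with $k\geq\max(2k_0+2,10)$, and $M=M_k$.

\section{Annular Braid Groups}\label{s:braids}

\subsection{Definitions}

Let $P\subset\C^*$ be the set of $n$th roots of unity, and let $B$ be the braid group of $\C^*$ based at $P$. Equivalently, $B$ is the group of isotopy classes of compactly supported homeomorphisms of $\C$ that fix $0$ and preserve $P$. We refer to \cite{FM} for mapping class groups.

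An \emph{arc} is an embedded path in $\C^*$ that joins two distinct points of $P$ and otherwise avoids $P$. It has a half-twist $\sigma_a$. An \emph{$r$-disc} is a closed disc $D\subset\C^*$ that contains exactly $r$ points of $P$, all in its interior. Write $T_D$ for the Dehn twist about its boundary. Let $a_i$, for $i\in\Z/n$, be the consecutive arcs of the unit circle, and put $\sigma_i=\sigma_{a_i}$.

Let $G\subset B$ be the subgroup of braids whose strands have total winding number zero about the origin. It is the affine braid group (see, e.g.,~\cite{KP}), with generators $\sigma_i$ and relations
\begin{equation}\label{e:braid}
\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1},\qquad \sigma_i\sigma_j=\sigma_j\sigma_i\quad(j\neq i\pm1).
\end{equation}
Identify $\C^{n-1}$ with the space of monic polynomials of degree $n$ and constant term $-1$. Let $Y\subset\C^{n-1}$ be the open set where the roots are distinct. The constant term exhibits the configuration space of $\C^*$ as a fiber bundle over $\C^*$ with fiber $Y$, so $G=\pi_1(Y)$.

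\begin{definition}
The \emph{twist subgroup} $\Theta\subset G$ is generated by the elements $\sigma_a^p$ for arcs $a$, the elements $T_D^2$ for $3$-discs and $5$-discs $D$, and the elements $T_D^p$ for $4$-discs $D$.
\end{definition}

This subgroup is normal in $B$. The group $B$ is transitive on arcs and on $r$-discs. For $r<n$, so is $G$, because we can correct the winding number by moving a point outside the disc. Hence $\Theta$ is the normal closure in $G$ of
\begin{equation}\label{e:twists}
\sigma_1^p,\qquad(\sigma_1\sigma_2)^6,\qquad(\sigma_1\sigma_2\sigma_3)^{4p},\qquad(\sigma_1\sigma_2\sigma_3\sigma_4)^{10}.
\end{equation}

\subsection{The homological representation}

Consider the Riemann surface
\[S=\{(u,w)\in\C^2\mid w^2=e^{2\pi i nu}-1\},\]
mapped to $\C^*$ by $e^{2\pi iu}$. It is a double cover of the $u$-plane branched along $\frac1n\Z$. It retracts onto the preimage of the real line, which is an infinite chain of circles. These circles give a basis $(v_i)_{i\in\Z}$ of $H_1(S;\F)$, with intersection numbers $v_i\cdot v_{i+1}=1$ and $v_i\cdot v_j=0$ for $j\neq i\pm1$. The involution $w\mapsto -w$ acts as $-1$. One of the two lifts of $u\mapsto u+1$ sends each $v_i$ to $v_{i+n}$; call it $t$. This identifies the deck group of $S\to\C^*$ with $A$. The resulting character $\chi\colon\pi_1(\C^*\setminus P)\to A$ takes the value $-1$ on meridians of $P$.

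Now $H_1(S;\F)$ is a free $R$-module with basis $v_1,\dots,v_n$ and pairing
\[\ip{x,y}=\sum_{j\in\Z}(x\cdot t^jy)\,t^j.\]
Because $n$ is odd, $v_1,\dots,v_{n-1}$ span a copy of $H^k$. The vector $m_0=v_1+v_3+\dots+v_{2n-1}$ is orthogonal to this span and congruent to $v_n$ modulo it, and $\ip{m_0,m_0}=\ip{m_0,v_n}=t-t^{-1}$. We may thus identify $H_1(S;\F)$ with $M$.

Each element of $B$ preserves $\chi$, so it has a unique lift to $S$ that is the identity over a neighborhood of $\infty$. The lift commutes with $A$, and we obtain
\[\rho\colon B\to\U(M).\]
The preimage of an arc $a$ is a disjoint union of circles. With both orientations, their classes form an orbit $Av_a$, and we call them the \emph{classes over $a$}. The half-twist $\sigma_a$ lifts to the product of the Dehn twists about these circles. With the appropriate sign convention, $\rho(\sigma_a)=\tau_{v_a}$. In particular, $\rho(G)\subseteq\SU(M)$.

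\begin{lemma}\label{l:twists}
The twist subgroup $\Theta$ lies in the kernel of $\rho$.
\end{lemma}

\begin{proof}
We have $\tau_v^p=1$ for every isotropic $v$. If $D$ is a $3$-disc or a $5$-disc, then each component of its preimage is a compact surface with connected boundary. The lift of $T_D^2$ is the product of the twists about these boundaries, which are null-homologous. If $D$ is a $4$-disc, then each component has two homologous boundary circles. Thus $\rho(T_D)=\tau_v^2$, where $v$ is the class of one such circle.
\end{proof}

Suppose that the $4$-disc $D$ contains disjoint arcs $a$ and $c$. Their complement in $D$ is a pair of pants, which lifts to $S$. So in the last formula, $v=v_a+v_c$ for suitable classes over $a$ and $c$.

\subsection{Handles}

\begin{definition}
A \emph{handle} is an ordered pair of arcs $(a,b)$ that share one endpoint and are otherwise disjoint. A \emph{marking} of it is a hyperbolic pair $(e,f)$ of classes over $a$ and $b$. Let $\cG$ be the graph whose vertices are the isotopy classes of marked handles, where two vertices are adjacent if they have disjoint representatives.
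\end{definition}

The markings of a given handle form a single $A$-orbit. Remembering only the marking gives a $G$-equivariant map $\varphi\colon\cG\to\cX(M)$.

\begin{lemma}\label{l:handles}
The group $G$ is transitive on the vertices and on the ordered edges of $\cG$, and $\cG$ is connected.
\end{lemma}

\begin{proof}
By change of coordinates, $B$ is transitive on ordered pairs of disjoint unmarked handles. So is $G$, since a point on neither handle can be moved around the origin. Let $D$ be a disc neighborhood of one of the two handles. Then $T_D$ multiplies its marking by $-1$ and fixes the other marking. Next, carry $D$ once around the origin, and carry three spare points once around in the opposite direction, keeping the other handle fixed. This gives an element of $G$. Lifting the motion to the $u$-plane shows that it multiplies the first marking by $\pm t^{\pm1}$ and the second by $\pm1$. This proves transitivity on ordered edges. Every vertex lies on an edge, so $G$ is transitive on vertices.

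For connectedness we use the method of \cite{Putman}. Let $y$ be a marking of $(a_1,a_2)$. For each $i$, some handle $(a_j,a_{j+1})$ is disjoint from $a_1$, $a_2$, and $a_i$. Any marking of it is adjacent to both $y$ and $\sigma_iy$. Since the $\sigma_i$ generate $G$, the orbit of $y$ lies in one component.
\end{proof}

\section{Pushing Subgroups}\label{s:pushing}

In this section, we show that $G/\Theta$ contains faithful copies of the groups $\cP_e$.

\subsection{Definitions}

Fix an arc $a$ and a class $e$ over it. Let $P'$ be the set of the $\ell=n-2$ points of $P$ that are not on $a$. Shrink $a$ so that it can serve as the base point of $\pi=\pi_1(\C^*\setminus P')$. Let $\hat L_a\subset B$ be the group generated by $\sigma_a$ and the braids that push $a$ along loops in $\C^*\setminus P'$. The element $\sigma_a$ is central in $\hat L_a$, and pushing defines a surjection $\pi\to\hat L_a/\langle\sigma_a\rangle$.

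\begin{definition}
The \emph{pushing subgroup} of $a$ is $L_a=\hat L_a\cap G$. It is generated by $\sigma_a$ and the pushes along loops of winding number zero.
\end{definition}

Every braid that preserves $a$ normalizes $L_a$. Suppose that a simple loop bounds a disc $D'$. Up to orientation and a power of $\sigma_a$, the push along it is
\begin{equation}\label{e:push}
T_DT_{D'}^{-1},
\end{equation}
where $D$ is a disc that contains $D'$, $a$, and no further points of $P$ \cite[Section~4.2]{FM}.

Since $\chi$ is trivial on the loop around $a$, it induces a character of $\pi$. This defines a cover $S'\to\C^*$ branched along $P'$. As for $S$, the module $H_1(S';\F)$ is free of rank $\ell$, with a basis lying over the consecutive arcs of a circle through $P'$.

\begin{lemma}\label{l:pushaction}
Sending classes over arcs to classes over the same arcs gives an isomorphism $H_1(S';\F)\cong e^\perp/Re$. The push along $\gamma\in\pi$ acts trivially on this module and multiplies $e$ by $\chi(\gamma)^{\pm1}$. If $\gamma$ is conjugate to the loop around an arc $c$ with endpoints in $P'$, then the push lies in $\cU_e$, and its image under $\theta$ is twice a class over $c$.
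\end{lemma}

\begin{proof}
Let $S^\circ$ be the complement in $S$ of the circles over $a$. It is also the complement of a discrete set in $S'$. The homology of $S^\circ$ surjects onto both $e^\perp$ and $H_1(S';\F)$. The kernel of the second map is spanned by the loops around the punctures, which map into $Re$. We get a surjection $H_1(S';\F)\to e^\perp/Re$ of free modules of rank $\ell$, which must be an isomorphism.

The pushing isotopy lifts to $S'$. Hence the push is trivial on $H_1(S';\F)$, and it permutes the punctures by the deck transformation $\chi(\gamma)^{\pm1}$. Finally, by \eqref{e:push}, the push around $c$ acts as $(\tau_{e+v_c}^2\tau_{v_c}^{-2})^{\pm1}$ times a power of $\tau_e$. This sends $f$ to $f\mp2v_c$ modulo $Re$.
\end{proof}

\begin{definition}
Let $Q$ be the quotient of $\pi$ by the relations $\gamma^2=1$ when $\gamma$ bounds a disc containing one or three points of $P'$, and $\gamma^p=1$ when it bounds a disc containing two. Let $Q_0\subset Q$ be the kernel of $\chi$.
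\end{definition}

The factors in \eqref{e:push} commute with each other and with $\sigma_a$. Pushing therefore induces a surjection
\begin{equation}\label{e:Q}
Q\to\hat L_a/(\hat L_a\cap\Theta)\langle\sigma_a\rangle.
\end{equation}

\subsection{Simple meridians}

The defining relations of $Q$ involve only embedded discs. The next lemma lets us apply them to arbitrary loops. A meridian is \emph{simple} if it reaches its puncture along an embedded path.

\begin{lemma}\label{l:simple}
Let $\Sigma$ be a connected oriented surface with a base point on its boundary, and let $w$ be an interior point. The kernel of $\pi_1(\Sigma\setminus w)\to\pi_1(\Sigma)$ is generated by simple meridians of $w$.
\end{lemma}

\begin{proof}
Move the base point to a point $x$ inside a collar of the boundary that does not contain $w$. The pure braid group of $\Sigma$ on the strands $x,w$ has normal subgroups $F_x=\pi_1(\Sigma\setminus w,x)$ and $F_w=\pi_1(\Sigma\setminus x,w)$. Their intersection is the kernel of $F_x\to\pi_1(\Sigma)$, and it is also the kernel of $F_w\to\pi_1(\Sigma)$. Choose an embedded path from $x$ to $w$ that leaves the collar once. The full twist $h$ along it is a simple meridian in both groups. We have $F_w=F*\langle h\rangle$, where $F$ is the fundamental group of the complement of the collar. Hence $F_x\cap F_w$ is generated by the elements $ghg^{-1}$ with $g\in F$. Conjugation by $g$ acts on $F_x$ through a homeomorphism that is the identity on the collar, so $ghg^{-1}$ is a simple meridian.
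\end{proof}

\begin{lemma}\label{l:sign}
Let $c$ be an arc with endpoints in $P'$, and let $u\in\pi_1(\C^*\setminus(P'\cup c))$ be a loop around $c$. If $g$ is an element of this group with winding number zero, then $gug^{-1}=u^{\chi(g)}$ in $Q$.
\end{lemma}

\begin{proof}
Here $\chi(g)=\pm1$. The elements of winding number zero form a normal subgroup, so we may put the base point on the boundary of a neighborhood of $c$ and take $u$ to be that boundary. If $h$ is a simple meridian of another point of $P'$, then $h^2=(hu)^2=1$ in $Q$, and so $h$ inverts $u$. By Lemma~\ref{l:simple}, the statement holds for every $g$ in the normal subgroup generated by these meridians. The elements of winding number zero are normally generated by the meridians and $u$. But in $Q$, the element $u$ is a power of $u^2=(uhu^{-1})h$, so it already lies in the image of that normal subgroup.
\end{proof}

\subsection{The local comparison}

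\begin{prop}\label{p:local}
We have $\rho(L_a)=\cP_e$ and $L_a\cap\ker\rho\subseteq\Theta$.
\end{prop}

\begin{proof}
We will show that $Q_0\to\cU_e/\langle\tau_e\rangle$ is an isomorphism. This suffices. Indeed, the push around a single point sends $e$ to $-e$, so $L_a$ surjects onto $\cP_e$. An element of $L_a\cap\ker\rho$ comes from $Q_0$ by Lemma~\ref{l:pushaction}, so it lies in $\Theta\langle\sigma_a\rangle$ by \eqref{e:Q}. Since $\tau_e$ has order $p$, it lies in $\Theta$.

Place $P'$ on the unit circle and the base point outside it. Let $h_1,\dots,h_\ell$ be the meridians of the consecutive points, approached from outside. Let $\gamma$ be a large circle through the base point, oriented so that the rule $h_{i+\ell}=\gamma h_i\gamma^{-1}$ continues this sequence to all $i\in\Z$. The $h_i$ are involutions in $Q$ that generate the subgroup of winding number zero. Hence $Q_0$ is generated by the elements $u_i=h_ih_{i+1}$. Each $u_i$ is a loop around an arc $c_i$ of the circle, and $u_i^p=1$. With congruences taken modulo $\ell$, the following hold:
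\begin{enumerate}
\item\label{i:one} $u_i$ commutes with $u_j$ if $j\not\equiv i\pm1$, and also if $j=i+1$;
\item\label{i:two} $u_i$ commutes with $u_{j-1}u_{j+1}$ if $j\equiv i$;
\item\label{i:three} $u_iu_{i+1}$ commutes with $u_ju_{j+1}$ if $j\equiv i$.
\end{enumerate}
The first two follow from Lemma~\ref{l:sign} for $c_i$, together with the observations that $h_{i+1}$ inverts $u_i$ and that $u_{j-1}u_{j+1}=h_{j-1}u_jh_{j+2}$. The third is Lemma~\ref{l:sign} for the arc that joins the $i$th and $(i+2)$nd points outside the circle. The loop around that arc is $h_ih_{i+2}=u_iu_{i+1}$.

In any group, if $x$ commutes with $y'y$, then $[y,x]=[y'^{-1},x]$. So for $j\equiv i+1$ and signs $\epsilon,\epsilon'$, relations \eqref{i:one} and \eqref{i:two} give
\begin{equation}\label{e:slide}
[u_i^{\epsilon},u_j^{\epsilon'}]=[u_{i+2}^{-\epsilon},u_j^{\epsilon'}]=[u_{i+2}^{-\epsilon},u_{j+2}^{-\epsilon'}].
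\end{equation}
Applying this twice, we get $[u_i,u_j]=[u_{i+4},u_{j+4}]$. The left side commutes with $u_r$ unless $r\equiv i-1,\dots,i+2$, and the right side commutes with $u_r$ unless $r\equiv i+3,\dots,i+6$. Since $\ell\geq8$, this element is central in $Q_0$. Thus $[Q_0,Q_0]$ is generated by the central elements
\[z_i(d)=[u_i,u_{i+1+d\ell}],\]
which satisfy $z_i(d)^p=1$ and $z_i(0)=1$. The first equality of \eqref{e:slide} now reads $z_i(d)=z_{i+1+d\ell}(-d)$, while \eqref{i:three} reads $z_i(d)=z_{i+d\ell}(-d)$. It follows that $z(d)=z_i(d)$ is independent of $i$ and that $z(d)=z(-d)$. Every element of $Q_0$ is therefore a finite product
\begin{equation}\label{e:normalform}
\prod_{i\in\Z}u_i^{\alpha_i}\prod_{d\geq1}z(d)^{\beta_d},\qquad\alpha_i,\beta_d\in\F.
\end{equation}

We now compute the images of these generators. By Lemma~\ref{l:pushaction}, $\theta(u_1),\dots,\theta(u_\ell)$ is an $R$-basis of $e^\perp/Re$, and $\theta(u_{i+\ell})=\pm t^{\pm1}\theta(u_i)$ with signs independent of $i$. So the $\theta(u_i)$, for $i\in\Z$, form an $\F$-basis. Since $c_1$ and $c_2$ meet once, $\ip{\theta(u_1),\theta(u_2)}=4\mu$ for some $\mu\in A$. From $z(0)=1$ and \eqref{e:commutator}, we get $\mu+\bar\mu\in\F$, so $\mu=\pm1$. Thus $z(d)$ maps to $E(0,\pm4(t^d+t^{-d}))$. For $d\geq1$, these elements form a basis of $R^+/\F$. Hence the expressions \eqref{e:normalform} map bijectively onto $\cU_e/\langle\tau_e\rangle$.
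\end{proof}

\begin{corollary}\label{c:stabilizers}
Let $y_1,\dots,y_j$ be disjoint marked handles, with $0\leq j\leq2$, and let $N\subseteq M$ be the orthogonal complement of their markings. The subgroup of $G$ fixing each $y_i$ maps onto $\SU(N)$. In particular, $\rho(G)=\SU(M)$.
\end{corollary}

\begin{proof}
Choose a further disjoint handle $(a,b)$ with marking $(e,f)$. Consider the group generated by $\sigma_a$ and the pushes of $a$ along loops of winding number zero that avoid the handles $y_i$. It fixes each $y_i$, so it maps into the group $\cP_e$ of the form $N$. We claim that it maps onto that group.

Over a disc neighborhood of $y_i$, each component of $S'$ has connected boundary. By Mayer--Vietoris, $H_1(S';\F)$ is spanned by the classes over the arcs of the $y_i$ and by the loops that avoid the preimages of these discs. The surjection $\pi_1(S')\to Q_0\to e^\perp/Re$ given by $\theta$ takes the classes of the first kind into the span of the markings, and the loops of the second kind into $(e^\perp\cap N)/Re$. The latter loops must therefore map onto $(e^\perp\cap N)/Re$. This module contains a hyperbolic pair, so by \eqref{e:commutator} their commutators give all of $R^+$. The push around a single point supplies the sign, which proves the claim.

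The same holds for $b$ and $\cP_f$. Since $N\cong M_{k-j}$, Proposition~\ref{p:generation} applies.
\end{proof}

\begin{lemma}\label{l:generate}
For any handle $(a,b)$, the images of $L_a$ and $L_b$ generate $G/\Theta$.
\end{lemma}

\begin{proof}
We may take $(a,b)=(a_1,a_2)$. Let $J$ be the subgroup of $G/\Theta$ that they generate; it contains $\sigma_1$ and $\sigma_2$. Put
\[x_3=\sigma_3^2,\qquad x_2=\sigma_2^{-1}x_3\sigma_2,\qquad x_1=\sigma_1^{-1}x_2\sigma_1.\]
By \eqref{e:push}, the braids $x_1x_2=\sigma_3(\sigma_2\sigma_1^2\sigma_2)\sigma_3^{-1}$ and $x_2x_3=\sigma_3\sigma_2^2\sigma_3$ are pushes of $a_1$ and $a_2$, respectively, around a single point. Hence $J$ contains them, and it contains $x_1x_3=\sigma_1^{-1}(x_2x_3)\sigma_1$. It then contains
\[(x_2x_3)(x_1x_3)^{-1}(x_1x_2)=x_2^2\]
and so also $\sigma_3^4$. Since $p$ is odd, $\sigma_3\in J$.

By change of coordinates, $\sigma_c\in J$ for every arc $c$ that extends the handle, at either end, to a chain of three arcs. This includes $a_n$. For $4\leq i\leq n-1$, choose such an arc $c$ that meets $a_i$ only in one endpoint. Then $\sigma_i(c)$ is another such arc, and its half-twist is $\sigma_i\sigma_c\sigma_i^{-1}=\sigma_c^{-1}\sigma_i\sigma_c$. Hence $\sigma_i\in J$.
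\end{proof}

\section{Realization Theorem}\label{s:realization}

\subsection{Reduction to a presentation}

We first deduce Theorem~\ref{t:main} from the following statement, whose proof occupies the next subsection.

\begin{prop}\label{p:presentation}
The representation $\rho$ induces an isomorphism $G/\Theta\cong\SU(M)$. Equivalently, $\SU(M)$ is presented by the generators $\sigma_i$, for $i\in\Z/n$, subject to \eqref{e:braid} and the vanishing of the four words \eqref{e:twists}.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:lattice}, $\Gamma=\SU(M)$ is a lattice. Let $\Gamma'\subset\Gamma$ be the subgroup acting trivially on $M/(t-1)M$, and let $Y'\to Y$ be the finite \'etale cover with group $\Phi=\Gamma/\Gamma'$. Normalize $\C^{n-1}$ in $Y'$, and take a $\Phi$-equivariant projective resolution $X'$ that is an isomorphism over $Y'$. Then $X'$ is smooth, quasi-projective, and proper over $\C^{n-1}$. We claim that the kernel of the surjection $\pi_1(Y')\to\pi_1(X')$ is $\Theta$.

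This kernel is normally generated by the meridians of the divisors in $X'\setminus Y'$. Such a meridian projects to a loop that stays close to a single polynomial. The roots of that polynomial are nonzero, so they lie in a disc in $\C^*$. The loop is therefore conjugate in $B$ to an element $g$ of $\langle\sigma_1,\dots,\sigma_{n-1}\rangle$. The matrix of $\rho(g)$ in the basis $m_0,v_1,\dots,v_{n-1}$ has entries in $\F$. It is also the identity modulo $t-1$, so it is the identity. By Proposition~\ref{p:presentation}, the meridian lies in $\Theta$.

Conversely, let $2\leq r\leq5$. Consider polynomials depending on a small parameter $s$ with $r$ roots $z_0(1+\zeta s)$, where $\zeta^r=1$. Keep the other roots fixed, except that one is divided by $1-(-s)^r$ to preserve the constant term. As $s$ goes around $0$, the braid is $T_D$ for an $r$-disc $D$. For $r=2$, the family depends only on $s^2$, and a loop in that parameter gives a half-twist. By replacing the parameter by a power, we see that each word in \eqref{e:twists} is freely homotopic to the boundary of a germ of a parametrized algebraic curve in $\C^{n-1}$ that leaves $Y$ only at its center. The word lies in $\pi_1(Y')$, so the punctured germ lifts to $Y'$. Every lift extends to $X'$ by properness. Thus all $G$-conjugates of the word die in $\pi_1(X')$, which proves the claim.

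Following Serre \cite{Serre}, choose a simply connected smooth projective variety $Z$ with a free action of $\Phi$. The open subset $(Y'\times Z)/\Phi$ of the smooth variety $(X'\times Z)/\Phi$ is a bundle over $Y$ with fiber $Z$, so its fundamental group is $G$. By the claim,
\[\pi_1\bigl((X'\times Z)/\Phi\bigr)\cong G/\Theta\cong\Gamma.\]
Finally, a general hyperplane section of a smooth connected quasi-projective variety of dimension at least three has the same fundamental group \cite[Part~II, \S5.1]{GM}. Taking such sections repeatedly gives the surface $X$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:presentation}}

\begin{proof}
Let $K$ be the kernel of $\rho\colon G\to\SU(M)$. This map is surjective by Corollary~\ref{c:stabilizers}, and $\Theta\subseteq K$ by Lemma~\ref{l:twists}. For a vertex $y$ of $\cG$, write $G_y$ for its stabilizer. Let $K_0$ be the normal subgroup generated by the groups $K\cap G_y$.

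We first show that $K=K_0$, by a path-lifting argument as in \cite{Armstrong}. By Corollary~\ref{c:stabilizers}, $G_y$ is transitive on the vertices and on the ordered edges of the link of $\varphi(y)$ in $\cX(M)$. Since $y$ lies on a triangle of $\cG$, every edge and every triangle at $\varphi(y)$ has a lift at $y$. Suppose that $y'$ and $y''$ are neighbors of $y$ with $\varphi(y')=\varphi(y'')$. By Lemma~\ref{l:handles}, $y''=gy'$ for some $g\in G_y$. Then $\rho(g)$ fixes $\varphi(y)$ and $\varphi(y')$, so Corollary~\ref{c:stabilizers} gives $g'\in G_y\cap G_{y'}$ with $\rho(g')=\rho(g)$. The element $gg'^{-1}\in K\cap G_y$ takes $y'$ to $y''$.

Consequently, an edge path in $\cX(M)$ starting at $\varphi(y)$ has a lift starting at $y$. The $K_0$-orbit of the endpoint of the lift depends only on the homotopy class of the path. Given $\kappa\in K$, join $y$ to $\kappa y$ in the connected graph $\cG$. The image of this path is a loop, and it is null-homotopic by Theorem~\ref{t:friedrich}. Hence $\kappa y\in K_0y$, and so $\kappa\in K_0$.

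Next, let $\kappa\in K\cap G_y$, where $y$ is a marking of $(a,b)$. Since $\kappa$ normalizes $L_a$, Proposition~\ref{p:local} gives
\[[\kappa,L_a]\subseteq L_a\cap K\subseteq\Theta,\]
and similarly for $L_b$. By Lemma~\ref{l:generate}, $\kappa$ is central in $G/\Theta$. Thus $K/\Theta$ is central, and there is an exact sequence
\[H_2(\SU(M))\to K/\Theta\to H_1(G/\Theta).\]
The first group vanishes by Proposition~\ref{p:homology}. The last is cyclic, and by \eqref{e:twists} it is killed by $p$, $12$, and $40$, so it vanishes too. Therefore $K=\Theta$.
\end{proof}

\subsection{Characteristic zero}

For comparison, we include the negative statement from the introduction. It is a direct combination of known theorems.

\begin{prop}\label{p:charzero}
Let $\mathbf{G}$ be an absolutely almost simple group of rank at least two over a finite extension $L$ of $\Q_q$, for any prime $q$. No lattice in $\mathbf{G}(L)$ is the fundamental group of a smooth complex quasi-projective variety.
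\end{prop}

\begin{proof}
Suppose that $\Gamma=\pi_1(X)$ is such a lattice. It is Zariski dense, and $H^1(\Gamma,W)=0$ for every finite-dimensional representation $W$ in characteristic zero \cite[Chapters~II and~IX]{Margulis}. After an identification $\bar L\cong\C$, the adjoint representation is irreducible, has trivial determinant, and has an open orbit in the representation variety. By \cite{EK}, the representations with quasi-unipotent monodromy at infinity are Zariski dense in that variety, so the adjoint representation is one of them. By \cite{EG}, an irreducible cohomologically rigid local system with finite determinant and quasi-unipotent monodromy at infinity is integral. Hence the traces of the adjoint representation are bounded in $L$. By irreducibility, its image is bounded, which is impossible for a lattice in a noncompact group.
\end{proof}

\appendix

\section{Stable homology of stabilizers}\label{a:appendix}

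This appendix proves the vanishing statement used in Proposition~\ref{p:homology}. Write $H^\infty=\bigcup_jH^j$, $\U_\infty=\bigcup_j\U(H^j)$, and $\SU_\infty=\bigcup_j\SU(H^j)$.

\begin{definition}
A \emph{frame} is a finite sequence $\omega=(\omega_1,\dots,\omega_r)$ that is a basis of a direct summand of the module $H^\infty$. Its Gram matrix is arbitrary. Let $S(\omega)\subseteq\SU_\infty$ be the subgroup fixing each $\omega_i$.
\end{definition}

\begin{theorem}\label{t:stable}
For every frame $\omega$, we have $H_1(S(\omega))=H_2(S(\omega))=0$.
\end{theorem}

For stabilizers in symplectic groups, stability in all degrees was proved by Sierra--Wahl \cite{SW}. Like them, we use a complex of vectors that pair to $1$ with the vector being fixed.

\subsection{The empty frame}

Let $\GW_i$ denote the $K$-theory of nonsingular skew-hermitian forms. Thus $\GW_1(R)=H_1(\U_\infty)$, the commutator subgroup of $\U_\infty$ is perfect, and its second homology is $\GW_2(R)$. For the involution $\bar t=t^{-1}$, the fundamental theorem of hermitian $K$-theory states that
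\[\GW_i(\F[t,t^{-1}])\cong\GW_i(\F)\oplus\GW_{i-1}(\F)\qquad(i\geq1).\]
It goes back to Karoubi \cite{Karoubi}; see \cite{Nine} for a general version. Over $\F$, these are the symplectic $K$-groups. We have $\GW_0(\F)=\Z$, and $\GW_1(\F)=\GW_2(\F)=0$ because $\Sp_{2g}(\F)$ is perfect with trivial Schur multiplier for large $g$ \cite{Steinberg}. Hence $\GW_1(R)\cong\Z$ and $\GW_2(R)=0$.

Multiplication by $t$ on $H$ is an isometry whose determinant has infinite order. The determinant is therefore injective on $\GW_1(R)$, and $\SU_\infty$ is the commutator subgroup of $\U_\infty$. We conclude that
\begin{equation}\label{e:empty}
H_1(\SU_\infty)=H_2(\SU_\infty)=0.
\end{equation}

\subsection{General frames}

Because $2$ is invertible, every skew-hermitian $r\times r$ matrix $C$ is the Gram matrix of a frame in $H^r$, namely the one with vectors $e_i-\frac12\sum_jC_{ij}f_j$. Call a frame \emph{new} if it lies in coordinate planes that have not yet been used. A \emph{dual} of $\omega$ is a sequence $\eta=(\eta_1,\dots,\eta_r)$ with $\ip{\omega_i,\eta_j}$ the identity matrix and $\ip{\eta_i,\eta_j}=0$. Duals exist: choose vectors satisfying the first condition, and add a new frame with the opposite Gram matrix. The span of $(\omega,\eta)$ is nonsingular, and it is isometric to $H^r$.

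\begin{lemma}\label{l:witt}
The group $\SU_\infty$ is transitive on the frames with a given Gram matrix.
\end{lemma}

\begin{proof}
After adjoining duals, we may suppose that the Gram matrix is invertible and of even size. Choose a new frame with the same Gram matrix. Each of two given frames can be exchanged with the new one by an isometry that is trivial on their common orthogonal complement. This isometry has determinant $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stable}]
By \eqref{e:empty}, we may assume $r\geq1$. Let $W$ be the semisimplicial set whose $j$-simplices are the sequences $(\eta^0,\dots,\eta^j)$ of duals of $\omega$ for which $(\omega,\eta^0,\dots,\eta^j)$ is a frame. Given finitely many simplices, add a new frame with zero Gram matrix to any dual of $\omega$. The result is a vertex that can be prepended to all of them. Hence $W$ is acyclic.

By Lemma~\ref{l:witt}, the $S(\omega)$-orbit of a simplex is determined by the pairings among the $\eta^i$. To any single simplex we can prepend a dual that is orthogonal to all of its vertices. Indeed, pairings with a frame can be prescribed freely, and we then add a new frame with the opposite Gram matrix. This operation is well defined on orbits, and it is a contracting homotopy for the augmented chain complex of $W/S(\omega)$. Thus the quotient is acyclic as well.

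Consider the spectral sequence
\[E^1_{j,q}=\bigoplus_{x\in W_j/S(\omega)}H_q(S(\omega,x))\ \Longrightarrow\ H_{j+q}(S(\omega)).\]
We have just seen that $E^2_{j,0}=0$ for $j>0$. If $\eta$ is a vertex, then by Lemma~\ref{l:witt} the span of $(\omega,\eta)$ can be moved to $H^r$, so $S(\omega,\eta)\cong\SU_\infty$. By \eqref{e:empty}, $E^1_{0,1}=E^1_{0,2}=0$. It follows that $H_1(S(\omega))=0$ for every frame $\omega$. Applying this to the frames $(\omega,x)$ gives $E^1_{1,1}=0$, and therefore $H_2(S(\omega))=0$.
\end{proof}

\end{document}
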